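# Finite-time cusp formation for viscous surface waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional free-boundary Navier–Stokes equations, with gravity and without surface tension or any other force, lose regularity in finite time from smooth data. The free surface remains a graph and forms a cusp $|x|^{2/3}$. The velocity stays bounded. The vorticity and the pressure blow up like $(T-t)^{-1}$, and the curvature like $(T-t)^{-2}$. The singularity is stable under symmetric perturbations. It occurs for every viscosity and depth, for data of arbitrarily small amplitude and energy, and also in the horizontally periodic three-dimensional problem.

## 1. Introduction

A viscous fluid occupies $\Omega(t)=\{-b<y<\eta(x,t)\}$, where $x\in\mathbb R/L\mathbb Z$. Put $D_t=\partial_t+u\cdot\nabla$, $\mathbb Du=\frac12(\nabla u+\nabla u^T)$ and $\mathbb S(u,p)=2\nu\mathbb Du-pI$. The viscous surface wave equations are

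$$
\begin{aligned}
&D_tu=\operatorname{div}\mathbb S(u,p)-ge_2,\quad \operatorname{div}u=0&&\text{in }\Omega(t),\\
&\mathbb S(u,p)\mathbf n=0,\quad \eta_t=u^2-u^1\eta_x&&\text{on }y=\eta,\\
&u=0&&\text{on }y=-b.
\end{aligned}\tag{1.1}
$$

We call a solution *symmetric* if $\eta,u^2,p$ are even in $x$ and $u^1$ is odd.

### Previous results

Local well-posedness goes back to Solonnikov [17] and Beale [2]. Wu [19] treated large data in high Sobolev spaces. Gui and Li [11] worked just above the Lipschitz threshold and stated a blow-up criterion. Small smooth data give global solutions [12, 18]. The question left by this theory is whether a solution can actually lose regularity. In a fixed two-dimensional domain it cannot.

The singularities constructed so far for the unforced problem are *splashes*. They are due to Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [4], to Coutand and Shkoller [5], and, with surface tension, to Giga and Gu [10]. In a splash, two distant parts of the surface collide while the velocity and the surface stay locally smooth. The blow-up announced by OpenAI in 2026 (see [16]) is of a different kind: it is three-dimensional, involves no free boundary, and uses a designed external force.

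Free-surface cusps are well known for Stokes flow, in which inertia is neglected [15, 7, 3]. In particular, Howison and Richardson [14] found exact Stokes flows, driven by a point sink, that form cusps in finite time. To our knowledge, no blow-up of curvature or vorticity has been proved for (1.1).

### Results

**Theorem 1.** Let $\nu=1$, $L=2\pi$, $b\ge4$ and $g>0$. Let $N\ge3$ be an integer and $\delta>0$. There are symmetric $C^\infty$ data, compatible to order $N$, with $\|u_{\rm in}\|_{W^{1,3}}\le\delta$ and with initial surface the trochoid

$$x=\alpha-(1-\varepsilon_0)\sin\alpha,\qquad y=-(1-\varepsilon_0)\cos\alpha\tag{1.2}$$

for some $\varepsilon_0>0$, whose $H^{2N}\times H^{2N+1/2}$ solution has maximal existence time $T<\delta$ and satisfies the following.

1. On $[0,T)$, the velocity is bounded in $L^\infty$ and in $W^{1,q}$ for every $q<4$, and $\eta$ is bounded in $C^{2/3}$. The surface converges uniformly to a graph $\eta(\cdot,T)$ that is $C^2$ away from $x=0$. In particular, there is no splash.

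2. There are constants $a_1,a_2>0$ such that $\Delta\eta=\eta(x,t)-\eta(0,t)$ satisfies
$$|x|=(1+o(1))\sqrt{\Delta\eta}\,\big(a_1(T-t)+a_2\Delta\eta\big)\qquad\text{as }(x,t)\to(0,T).$$
Consequently
$$\eta_{xx}(0,t)=\frac{2+o(1)}{a_1^2(T-t)^2},\qquad \eta(x,T)-\eta(0,T)=(1+o(1))\,|x/a_2|^{2/3}.$$

3. As $t\to T$,
$$(T-t)\|\operatorname{curl}u\|_{L^\infty}\to1,\qquad (T-t)\|p\|_{L^\infty}\to2.$$

The same conclusions hold for all symmetric data, compatible to order $N$, that are sufficiently close to these in $C^\infty$.

**Corollary 2.** Let $\nu,g,b,L,\delta>0$ and $N\ge3$ be arbitrary. There are $C^\infty$ data, compatible to order $N$, with $\|\eta_{\rm in}\|_{C^{2/3}}+\|u_{\rm in}\|_{W^{1,3}}\le\delta$, whose solution forms such cusps before time $\delta$. The same holds for the horizontally periodic problem in three dimensions.

As in the splash constructions, we start close to the singular geometry, so the initial slope is large. The three-dimensional solutions are independent of one horizontal variable. We do not treat nonsymmetric perturbations or the horizontally infinite slab.

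### The method

Let $\varepsilon(t)$ be the derivative, at the trough, of the conformal map onto the region below the surface. We show that $\varepsilon$ reaches zero with nonzero speed. To exclude an earlier collision of the two walls, we must control the cubic Taylor coefficient of the map while the map degenerates.

There are two main ingredients. First, a divided difference of the conformal map satisfies an equation whose singular terms are co-analytic Toeplitz operators. This structure also underlies the exact Stokes solutions and conservation laws of [14, 6]. The norms of these operators do not increase with the Sobolev index. A high norm therefore grows more slowly than scaling would allow, and interpolation controls the cubic coefficient.

Second, inertia is of lower order at the tip. We show this by energy estimates for $D_t^ju$, combined with Stokes estimates that are uniform up to the cusp.

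From now on $\nu=1$, $L=2\pi$, $b\ge 4$ and $n=2N+\frac12$. Constants may depend on $N,b,g$, but never on $\varepsilon$. The letter $\kappa$ denotes an arbitrarily small positive number.

## 2. Time derivatives and local theory

We say that $(v,p)$ solves $\mathrm{St}(F,G,d)$ in $\Omega$ if $v\in H^1$ vanishes on the bottom, $p\in L^2$, $\operatorname{div}v=d$, and

$$\int_\Omega F\cdot\xi+(\mathbb S(v,p)+G):\nabla\xi=0\tag{2.1}$$

for all $\xi\in H^1$ vanishing on the bottom.

For a solution of (1.1), put $v_j=D_t^ju$, $p_j=D_t^jp$ and $Y_j=(\nabla v_j,p_j)$. Differentiate the weak formulation in time, using test fields transported by the flow and the rule $D_t\nabla\xi=\nabla D_t\xi-\nabla\xi\nabla u$. This gives the hierarchy

$$(v_j,p_j)\ \text{ solves }\ \mathrm{St}(F_j,G_j,d_j),\qquad F_j=v_{j+1}+\delta_{j0}\,ge_2 .\tag{2.2}$$

Here $G_0=0$ and $d_0=0$. For $j\ge1$, the entries of $G_j$ and $d_j$ are universal linear combinations of monomials

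$$Y_{i_1}\cdots Y_{i_l},\qquad l\ge2,\qquad (i_1+1)+\dots+(i_l+1)=j+1,\tag{2.3}$$

each with at most one pressure factor.

Since the flow preserves area, $D_t$ is a derivation of the Jacobian bracket $\{\cdot,\cdot\}$. Applying $D_t^{j+1}$ to $\{x,y\}=1$ gives

$$d_j=-\sum_{i+k=j-1}\binom{j+1}{i+1}\{v_i^1,v_k^2\},\qquad |D_td_j|\lesssim\sum_{i+k=j-1}|\nabla v_{i+1}||\nabla v_k|.\tag{2.4}$$

Data are *compatible to order $N$* if there are $v_j\in H^{2N-2j}$ for $j\le N$ and $p_j\in H^{2N-2j-1}$ for $j<N$ such that:

- $v_0=u_{\rm in}$, and (2.2) holds for $j<N$;
- $\operatorname{div}v_N=d_N$, and $v_N\cdot e_2=0$ on the bottom.

These functions are determined by the data, since $(v_{j+1},p_j)$ is obtained from its predecessors by a Helmholtz decomposition. These are the usual compatibility conditions. They say that the formal Taylor expansion in time satisfies the boundary conditions to order $N-1$, which does not depend on the coordinates used to fix the domain.

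**Local existence (Wu [19]).** *Let $N\ge3$. Let $u_{\rm in}\in H^{2N}$ and $\eta_{\rm in}\in H^n$ be compatible to order $N$, with $\min\eta_{\rm in}>-b$. Then (1.1) has a unique solution on some time interval, with $\eta\in C_tH^n$ and*

$$v_j\in C_tH^{2N-2j}\cap L^2_tH^{2N-2j+1}\ \ (j\le N),\qquad p_j\in C_tH^{2N-2j-1}\cap L^2_tH^{2N-2j}\ \ (j<N).$$

In [19] this is formulated in three dimensions, in flattened coordinates and with normalized physical constants. By uniqueness, two-dimensional symmetric data give two-dimensional symmetric solutions.

Besides this theorem we use only classical elliptic and Sobolev estimates [1, 8].

## 3. Surfaces close to a cusp

### 3.1. Conformal variables

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and put

$$S=\{\zeta=\alpha+is:\alpha\in\mathbb T,\ s<0\},\qquad S_r=S\cap\{s>-r\},\qquad w=e^{-i\zeta}.$$

We regard bounded holomorphic functions on $S$ as functions of $w$ in the unit disc.

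For $\psi=\sum\psi_kw^k$ on $\mathbb T$, let $|\psi|_\sigma^2=\sum(1+|k|)^{2\sigma}|\psi_k|^2$. Let $P$ and $P_-$ project onto the modes $k\ge0$ and $k<0$. Let $\Lambda=i\partial_\alpha$, so that $\Lambda w^k=kw^k$. The operator $\Lambda^{-1}$ discards the zero mode.

For even $\eta$, let $f:S\to\{y<\eta(x)\}$ be the conformal map that sends $\zeta=0$ to $i\eta(0)$. Then

$$f=\zeta-i\varphi(w),\qquad f':=\partial_\zeta f=1-\Lambda\varphi,$$

where $\varphi$ is holomorphic with real Taylor coefficients. On $\mathbb T$ we have $\arg f'=\arctan\eta_x$, and $\log|f'|$ is its conjugate function. Hence $\varphi$ has the same Sobolev regularity as $\eta$. For a solution of (1.1), it is $C^1$ in time with values in $C^2$. We write $\tilde v=v\circ f$.

Define

$$\varepsilon=f'|_{w=1}>0,\qquad c=1-\varepsilon,\qquad \mathcal D\psi=\frac{\psi(w)-\psi(c)}{w-c},\qquad \gamma=\mathcal D\varphi .$$

Fix a small absolute constant $\delta_0$. An even surface is *admissible* if

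$$\varepsilon\le\delta_0,\qquad |\varphi(1)-1|+|\gamma-1|_{11/4}\le\delta_0,\qquad |\gamma|_n\le\varepsilon^{5/2-n}.\tag{3.1}$$

The trochoid (1.2) has $\varepsilon=\varepsilon_0$, $\varphi=cw$ and $\gamma=c$. For small $\varepsilon_0$ it is admissible for every $N$.

For bounded holomorphic $A=\sum A_lw^l$, put $\mathsf T_A\psi=P(\bar A\psi)$. Thus $(\mathsf T_A\psi)_k=\sum_l\bar A_l\psi_{k+l}$ for $k\ge0$. These operators commute with each other.

**Lemma 3.** Let $\sigma\ge0$. Then
$$|\mathsf T_A\psi|_\sigma\le\|A\|_{L^\infty}|\psi|_\sigma .$$
If $|A_l|\le(1+l)^\theta$ with $\theta\ge0$, then $|\mathsf T_A\psi|_\sigma\lesssim|\psi|_{\sigma+1+\theta}$. The same bounds hold for $\psi\mapsto P_-(A\psi)$.

*Proof.* Let $P_{\ge k}$ project onto the modes $\ge k$. We have $\|P_{\ge k}(\bar A\psi)\|_{L^2}\le\|A\|_{L^\infty}\|P_{\ge k}\psi\|_{L^2}$. On holomorphic functions, $|\cdot|_\sigma^2$ is a combination of the quantities $\|P_{\ge k}\cdot\|_{L^2}^2$ with nonnegative coefficients. This proves the first bound.

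The second follows from $|(\mathsf T_A\psi)_k|\le\sum_{j\ge k}(1+j)^\theta|\psi_j|$ and Hardy's inequality. Complex conjugation gives the last statement. ∎

Since $\mathcal D=\mathsf T_{w/(1-cw)}$, we obtain

$$|\mathcal D\psi|_\sigma\le\varepsilon^{-1}|\psi|_\sigma,\qquad |\mathcal D\psi|_\sigma\lesssim|\psi|_{\sigma+1}.\tag{3.2}$$

### 3.2. Geometry

Throughout the rest of Sections 3–5 the surface is admissible. Put

$$m=\mathcal Df'=-\Lambda\gamma-\gamma-c\,\mathcal D\gamma .$$

Then

$$f'=f'(c)+(w-c)m=\varepsilon\big(1+m-m(1)\big)+(w-1)m.\tag{3.3}$$

By (3.2), $|m|_{\sigma-1}\lesssim|\gamma|_\sigma$ for $\sigma\ge1$, and $\|m+1\|_{C^1}\lesssim|m+1|_{7/4}\lesssim\delta_0$. So $f'-(1+\varepsilon-w)$ vanishes at $w=1$ and has Lipschitz constant $O(\delta_0)$. It follows that

$$|f'|\simeq\varepsilon+|1-w|,\qquad |f'|\ge(1-C\delta_0)\varepsilon,\qquad |f''|\lesssim1.\tag{3.4}$$

Since $m(\pm1)$ is real, (3.3) also gives, on $\mathbb T$ and for $|\alpha|\le\pi$,

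$$\operatorname{Re}f'\simeq\varepsilon+\alpha^2,\qquad \operatorname{Im}f'=(1+O(\delta_0))\sin\alpha.\tag{3.5}$$

Moreover $|\varphi-w|\lesssim\delta_0$, so $f(S_2)\subset\Omega\cap\{y>-3\}$. Finally, (3.1) implies

$$\|\nabla(m,f')\|_{H^1(S)}\lesssim1,\qquad \|\nabla(m,f')\|_{H^{2N-1}(S)}\lesssim\varepsilon^{2-2N}.\tag{3.6}$$

By (3.5), $\eta$ is increasing on $(0,\pi)$, with bounded slope near $x=\pi$. Hence $\Omega\cap\{0<x<\pi\}$ is star-shaped with respect to a fixed small disc near $(\pi,-3)$. On this half of $\Omega$ and on its mirror image, the Poincaré, Sobolev, Korn and Bogovskii constants are therefore uniform.

In particular, $\|v\|_{H^1}\lesssim\|\mathbb Dv\|_{L^2}$ for fields vanishing on the bottom. Also, every $d\in L^2(\Omega)$ is the divergence of such a field with norm $\lesssim\|d\|_{L^2}$. To see this, remove the mean of $d$ on each half using a field $\chi_0(x)(y+b)e_2$, with $\chi_0$ a fixed bump function, and then apply Bogovskii's operator. Thus $\mathrm{St}(F,G,d)$ is uniquely solvable, and

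$$\|v\|_{H^1}+\|p\|_{L^2}\lesssim\|(F,G,d)\|_{L^2}.\tag{3.7}$$

### 3.3. Local norms

Cover $f^{-1}(\Omega)$ by discs whose radii are small fixed multiples of $\varepsilon$ and whose doubles have bounded overlap. Each disc is either centred on the boundary or has its double inside the domain. Let $B$ denote the intersection of such a disc with $f^{-1}(\Omega)$, and let $\zeta_B$ be its centre. Define

$$\|Z\|_{k,q}=\Big(\sum_B|f(B)|\;\big\|\tilde Z(\zeta_B+\varepsilon\,\cdot)\big\|^q_{H^k((B-\zeta_B)/\varepsilon)}\Big)^{1/q}.$$

By (3.4), $\varepsilon^4\lesssim|f(B)|\lesssim\varepsilon^2$. For $2\le q\le r<\infty$, the Hölder and Sobolev inequalities give

$$
\begin{gathered}
\|Z\|_{0,2}\simeq\|Z\|_{L^2},\qquad \|Z\|_{0,q}\lesssim\|Z\|_{L^q}\lesssim\|Z\|_{1,q},\\
\|Z\|_{k,r}\lesssim\varepsilon^{4/r-4/q}\|Z\|_{k,q},\qquad \|Z_1\cdots Z_l\|_{k,2}\lesssim\prod_i\|Z_i\|_{k+1,2l}.
\end{gathered}\tag{3.8}
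$$

If $(v,p)$ solves $\mathrm{St}(F,G,d)$ and $Y=(\nabla v,p)$, then for $1\le k\le2N$,

$$\|Y\|_{k,q}\lesssim\|Y\|_{0,q}+\varepsilon\|F\|_{0,q}+\varepsilon^2\|\nabla F\|_{k-2,q}+\|(G,d)\|_{k,q}.\tag{3.9}$$

The third term is absent when $k=1$. The estimate also holds with $\nabla v$ in place of $Y$ on both sides.

To prove this, rescale the double of $B$ by $\varepsilon$ and its image by $\varepsilon|f'(\zeta_B)|\lesssim\varepsilon$. By (3.4) and (3.6), the derivative of the rescaled conformal map is close to a constant of modulus one and is bounded in $H^{2N}$. The local estimates for the Stokes system with traction or Dirichlet conditions [1] therefore have uniform constants. Summing them gives (3.9).

For the version without pressure, bound the local $L^2$ norm of $p$ by those of $\nabla v,F,G$, by testing (2.1) with a field of prescribed divergence. On a patch centred on the free surface, this field need not vanish on the surface. On any other patch, first subtract the local mean of $p$.

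## 4. The Stokes problem near a cusp

In this section $(v,p)$ solves $\mathrm{St}(F,0,0)$ with $F\in L^2$. We identify vectors with complex numbers and put

$$Q=\partial_zv-\tfrac12p=\tfrac12(i\operatorname{curl}v-p),\qquad U=\tilde v|_{\mathbb T},\qquad \beta=-2\operatorname{Re}P_-(U/f').$$

The momentum equation is $4\partial_{\bar z}Q=F$. Since $\mathbb S\mathbf n=-p\mathbf n+2\partial_{\bar z}v\,\bar{\mathbf n}$, the traction condition is $pf'+2\partial_{\bar z}v\,\bar f'=0$. Write $\partial,\bar\partial$ for the derivatives in $\zeta$. The two equations are then equivalent to

$$4\bar\partial\tilde Q=\bar f'\tilde F,\qquad U_\alpha=f'\tilde Q\ \text{ on }\mathbb T.\tag{4.1}$$

Fix a cutoff $\chi(s)$ equal to $1$ for $s\ge-\frac12$ and to $0$ for $s\le-1$. Let $A$ be the holomorphic extension of the modes $k\ge1$ of $\tilde Q|_{\mathbb T}$, and write

$$\chi\tilde Q=A+R .$$

**Lemma 4.** There are holomorphic functions $\mathcal F_1,\mathcal F_2$ such that

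$$f'A=\Lambda(\mathsf T_A\varphi+\mathcal F_1),\qquad -iPU=\mathsf T_A\varphi+\mathcal F_2+\text{const}.\tag{4.2}$$

The quantities $Z_k=|(\mathcal D\mathcal F_1,\mathcal D\mathcal F_2,\beta)|_{k+3/2}+\|R\|_{H^{k+1}(S)}$ satisfy

$$Z_0\lesssim\|F\|_{L^2},\qquad Z_1\lesssim\|F\|_{H^1},\qquad Z_{2N-1}\lesssim\|\tilde F\|_{H^{2N-1}(S_2)}+\varepsilon^{2-2N}\|F\|_{H^1}.\tag{4.3}$$

*Proof.* **The identities.** Apply (2.1) to $\xi$ and $i\xi$, and change variables. With $V=\tilde\xi$, this gives

$$\int |f'|^2\tilde F\,\bar V-2\tilde pf'\,\overline{\partial V}+4\bar\partial\tilde v\,\overline{\bar\partial V}=0.$$

Let $\mathcal B\Theta=\sum_{k\ge1}\frac k\pi\big(\int_S\Theta\bar w^k\big)w^k$ be the Bergman projection on $S$. Choosing $V=\chi w^k$ for $k\ge1$, we get

$$2i\Lambda\mathcal B(\chi\tilde pf')=\mathcal B(f'\Theta),\qquad \Theta=\chi\bar f'\tilde F-2\tilde p\,\bar\partial\chi+4\bar\partial\tilde v\,\partial\chi/f'.$$

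Now $\chi\tilde p=-(A+\bar A+2\operatorname{Re}R)$ and $\mathcal B(f'A)=f'A$. Also, $\mathcal B(w^j\bar w^l)$ equals $\frac{j-l}{j}w^{j-l}$ for $j>l$ and vanishes otherwise. Hence $\mathcal B(f'\bar A)=-\Lambda\mathsf T_A\varphi$. This proves the first identity in (4.2), with

$$\mathcal F_1=-2\Lambda^{-1}\mathcal B(f'\operatorname{Re}R)+\tfrac i2\Lambda^{-2}\mathcal B(f'\Theta).$$

The second follows from $-i\Lambda U=f'A+f'R$ on $\mathbb T$, with

$$\mathcal F_2=\mathcal F_1+\Lambda^{-1}P(f'R|_{\mathbb T}).$$

**Bounds for $R$ and $\Theta$.** Write $R=\sum R_k(s)e^{-ik\alpha}$ and $\mathsf g=\bar\partial(\chi\tilde Q)$. Then $R_k'-kR_k=-2i\mathsf g_k$. We have $R_k(0)=0$ for $k\ge1$, and $R_k=0$ on $s\le-1$ for $k\le0$. Solving these equations and using Young's inequality gives $\|R\|_{H^{k+1}(S)}\lesssim\|\mathsf g\|_{H^k(S)}$.

Interior regularity controls the terms containing $\nabla\chi$. Together with (3.7) and (4.1), this yields

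$$\|R\|_{H^{k+1}(S)}+\|\Theta\|_{H^k(S)}\lesssim\|\bar f'\tilde F\|_{H^k(S_2)}+\|F\|_{L^2}.\tag{4.4}$$

By conformal invariance and Poincaré's inequality, $\|\bar f'\tilde F\|_{L^2(S_2)}\le\|F\|_{L^2}$ and $\|\tilde F\|_{H^1(S_2)}\lesssim\|F\|_{H^1}$.

Let $\mu$ be $m$ or $\bar f'$. By (3.6), multiplication by $\mu$ is uniformly bounded on $L^2$, $H^1$ and $H^2$. The Moser inequalities give

$$\|\mu X\|_{H^{2N-1}}\lesssim\|X\|_{H^{2N-1}}+\varepsilon^{2-2N}\|X\|_{H^1},\qquad \|\mu X\|_{H^{2N}}\lesssim\|X\|_{H^{2N}}+\varepsilon^{2-2N}\|X\|_{H^2}.$$

So for $k=0,1,2N-1$, the quantity $\|(R,mR,m\bar R)\|_{H^{k+1}}+\|(\Theta,m\Theta)\|_{H^k}$ obeys the bounds in (4.3).

**Bounds for $\mathcal D\mathcal F_1$ and $\mathcal D\mathcal F_2$.** Let $\mathcal T$ be one of three operators: $\Lambda^{-1}P(\cdot|_{\mathbb T})$ or $\Lambda^{-1}\mathcal B$ acting on $H^{k+1}(S)$, or $\Lambda^{-2}\mathcal B$ acting on $H^k(S)$. Then $\mathcal T$ maps boundedly into $H^{k+3/2}(\mathbb T)$, and the commutator $[\mathcal T,w]$ maps boundedly into $H^{k+5/2}(\mathbb T)$.

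For the first operator this follows from the trace theorem. For the other two, the $l$-th coefficient of $\Lambda^{-j}\mathcal BX$ is $2\int l^{1-j}e^{ls}X_l(s)\,ds$. For $l\geq 2$, that of the commutator is

$$2\int_{-\infty}^0\big(l^{1-j}e^{(l+1)s}-(l-1)^{1-j}e^{(l-1)s}\big)X_{l-1}(s)\,ds .$$

These two kernels have $L^2_s$ norms $O(l^{1/2-j})$ and $O(l^{-1/2-j})$, as required.

By (3.3),

$$\mathcal D\mathcal T(f'X)=f'(c)\,\mathcal D\mathcal TX+\mathcal T(mX)+\mathcal D[\mathcal T,w](mX).$$

Since $|f'(c)|\lesssim\varepsilon$, (3.2) bounds all three terms in $H^{k+3/2}$.

**Bound for $\beta$.** Let $\rho=\partial_\alpha^{-1}P_-(R|_{\mathbb T})$. By (4.1), $\partial_\alpha P_-U=P_-(f'\rho_\alpha)$. Hence $P_-U=P_-(f'\rho)-\partial_\alpha^{-1}P_-(f''\rho)$, and

$$P_-(U/f')=\rho-P_-\Big(\frac1{f'}\,\partial_\alpha^{-1}P_-(f''\rho)\Big).$$

By (3.4), $|\partial_w(1/f')|\lesssim|1-w|^{-2}$. Cauchy's formula on the circle $|w|=1-1/l$ then shows that the Taylor coefficients of $1/f'$ are uniformly bounded. Lemma 3 gives $|\beta|_{k+3/2}\lesssim|\rho|_{k+3/2}\lesssim\|R\|_{H^{k+1}}$. ∎

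To measure the rate at which the trough closes, we use the averages

$$\mathcal K_\ell(U)=\ell^{-2}\int_{-\ell}^\ell(\ell-|\alpha|)\,U_\alpha\,d\alpha .$$

Integration by parts gives

$$|\mathcal K_\ell(U)|\lesssim\ell^{-3/2}\|U\|_{L^2(\mathbb T)}.\tag{4.5}$$

**Lemma 5.**

(a) We have $|A_l|\lesssim(1+l)^\kappa\|F\|_{L^2}$. For every $q<4$,
$$|U|_{3/2}+\|(\nabla v,p)\|_{L^q(\Omega)}\lesssim\|F\|_{L^2}.$$

(b) There is a number $K$ such that $|K-\mathcal K_\ell(U)|\lesssim\ell^{1/2}\|F\|_{L^2}$ for $\varepsilon\le\ell\le1$.

(c) If $\|F\|_{L^2}+\varepsilon^2\|F\|_{H^1}\lesssim1$, then, with the same $K$,
$$\|A-K/f'\|_{L^\infty}+\|R\|_{L^\infty}+|\beta|_{5/3}+\|Q\|_{L^\infty(\Omega\setminus f(S_{1/2}))}\lesssim\varepsilon^{-1/3}.$$

*Proof.* (a) The quantity $X=|f'A|_{1/2}$ is finite, because $v\in H^2$ on each fixed domain. On $|w|=1-1/l$ we have $|f'A|\lesssim X\sqrt{\log l}$ and $\int|f'|^{-1}\lesssim\log l$. Thus $|A_l|\lesssim(1+l)^\kappa X$.

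Put $\psi=\mathcal D(\mathsf T_A\varphi+\mathcal F_1)$. Since $\mathsf T_A$ commutes with $\mathcal D$ and annihilates constants, (4.2) gives

$$\psi=\mathsf T_A(\gamma-1)+\mathcal D\mathcal F_1,\qquad f'A=w\psi+(w-c)\Lambda\psi.\tag{4.6}$$

Lemma 3 with $\theta=\frac1{12}$ gives

$$|\mathsf T_A(\gamma-1)|_{5/3}\le C\delta_0X.\tag{4.7}$$

Hence $X\le C|\psi|_{3/2}\le C\delta_0X+CZ_0$. For small $\delta_0$ we conclude that

$$X+|\psi|_{3/2}\lesssim\|F\|_{L^2}.\tag{4.8}$$

It follows that $f'\chi\tilde Q$ is bounded in $H^1(S)$ by $C\|F\|_{L^2}$. By (4.1) and (3.7), the same bound holds for $|U|_{3/2}$.

Therefore $f'\tilde p$ and $\partial\tilde v=if'\operatorname{Im}\tilde Q$ are bounded in $L^r(S_{1/2})$ for every $r<\infty$. The $W^{1,r}$ estimate for the Dirichlet problem $\Delta\tilde v=4\bar\partial(\partial\tilde v)$, $\tilde v|_{\mathbb T}=U$, bounds $\nabla\tilde v$ in $L^r(S_{1/4})$. With $Y=(\nabla v,p)$, we have

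$$\int_{f(S_{1/4})}|Y|^q=\int_{S_{1/4}}|f'\tilde Y|^q\,|f'|^{2-q}.$$

For $2\le q<4$, the weight $|f'|^{2-q}\lesssim|1-w|^{2-q}$ is bounded in some $L^{1+\kappa}$, so Hölder's inequality applies. In the rest of $\Omega$, use the usual $H^2$ estimate.

(b) Put $K=\psi(1)$. By (4.1) and (4.6),

$$U_\alpha-K=(w\psi-\psi(1))+(w-c)\Lambda\psi+f'R.$$

By (4.8), the first term is $O(|\alpha|^{1/2}\|F\|_{L^2})$. On $|\alpha|\le\ell$, the other two have $L^2$ norm $O(\ell\|F\|_{L^2})$. Averaging gives (b).

(c) Interpolating between $Z_0\lesssim1$ and $Z_1\lesssim\varepsilon^{-2}$ gives $Z_{1/6}\lesssim\varepsilon^{-1/3}$. This bounds $R$ and $\beta$. With (4.7) it also gives $\|\psi\|_{C^1}\lesssim|\psi|_{5/3}\lesssim\varepsilon^{-1/3}$. By (4.6) and (3.4), $|f'A-K|\lesssim\varepsilon^{-1/3}|f'|$.

Away from the free surface, interpolate between $\|Q\|_{H^1}\lesssim1$ and $\|Q\|_{H^2}\lesssim\varepsilon^{-2}$. ∎

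## 5. The hierarchy at a fixed time

The next lemma serves both for the evolution and for the construction of the data. In its hypotheses, $G_j$ and $d_j$ are arbitrary functions for $j\ge1$, and $G_0=0$, $d_0=0$.

**Lemma 6.** Suppose that (2.2) holds for $0\le j<N$ and that

$$\|v_j\|_{L^2}\le E\varepsilon^{2-2j}\qquad(1\le j\le N).\tag{5.1}$$

Let $0\le M\le2N-1$, and suppose that

$$\|(G_j,d_j)\|_{M-2j,2}\le\varepsilon^{7/4-2j}\qquad(2\le2j\le M).\tag{5.2}$$

Then, with constants depending on $E$,

$$\|Y_j\|_{M-2j,q}\lesssim\varepsilon^{-2j}\qquad(2j\le M,\ \ 2\le q<4).\tag{5.3}$$

Moreover, each monomial (2.3) with $2j\le M+1$ satisfies

$$\|Y_{i_1}\cdots Y_{i_l}\|_{M+1-2j,2}\lesssim\varepsilon^{\,l-2j-\kappa}.\tag{5.4}$$

*Proof.* Split $Y_j=Y_j'+Y_j''$, where $Y_j'$ comes from $\mathrm{St}(F_j,0,0)$ and $Y_j''$ from $\mathrm{St}(0,G_j,d_j)$. By Lemma 5(a), (3.7) and (3.8),

$$\|Y_j\|_{0,q}\lesssim\|F_j\|_{L^2}+\varepsilon^{-1}\|(G_j,d_j)\|_{L^2}\lesssim\varepsilon^{-2j}.$$

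By (3.8), the terms $\varepsilon\|F_j\|_{0,q}$ and $\|(G_j,d_j)\|_{M-2j,q}$ are also $O(\varepsilon^{-2j})$. So (3.9) gives

$$\|Y_j\|_{M-2j,q}\lesssim\varepsilon^{-2j}+\varepsilon^2\|Y_{j+1}\|_{M-2j-2,q},$$

with no last term when $M-2j\le1$. Downward induction on $j$ proves (5.3).

In (5.4), every factor has index $i\le j-1$. By (5.3) with $q$ close to $4$, and by (3.8),

$$\|Y_i\|_{M+2-2j,\,2l}\lesssim\varepsilon^{2/l-1-2i-\kappa}.$$

Multiply these bounds using (3.8), and note that $i_1+\dots+i_l=j+1-l$. ∎

Now let $G_j,d_j$ be the polynomials of Section 2. Assume (5.1), with $\varepsilon$ small in terms of $E$. Hypothesis (5.2) is empty for $M=0$, and (5.4) for $M$ implies (5.2) for $M+1$. By induction, (5.3) holds with $M=2N-1$, and

$$\|(G_j,d_j)\|_{2N-2j,2}\le\varepsilon^{7/4-2j}\qquad(1\le j\le N).\tag{5.5}$$

In particular, for $j<N$,

$$\|Y_j\|_{L^3}+\varepsilon^{1/8}\|Y_j\|_{L^4}+\varepsilon^{2/5}\|Y_j\|_{L^6}\le C_E\,\varepsilon^{-2j}.\tag{5.6}$$

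By (3.7)–(3.9) and (5.5), $\|Y_j''\|_{L^3}\lesssim\varepsilon^{-2/3}\|Y_j''\|_{1,2}\lesssim\varepsilon^{1-2j}$. Hence

$$\|p_j\|_{L^3}\le C\big(\|v_{j+1}\|_{L^2}+\delta_{j0}+\varepsilon^{1-2j}\big)\qquad(j<N),\tag{5.7}$$

where $C$ is *independent of $E$*.

## 6. Evolution up to the cusp

### 6.1. The equation for the surface

Consider a symmetric solution of (1.1) at a time when its surface is admissible, (5.1) holds and $\varepsilon$ is small. Apply Section 4 to $(u,p)$, with $F=v_1+ge_2$. By (5.1) and (5.6), the hypothesis of Lemma 5(c) holds.

The kinematic condition says that $(f_t-U)/f'$ is real on $\mathbb T$. By symmetry this function is odd in $\alpha$. Since $f_t/f'$ is holomorphic, it equals $\beta$. Thus

$$f_t=U+\beta f',\qquad U_t=\tilde v_1+\beta U_\alpha\qquad\text{on }\mathbb T,\tag{6.1}$$

and $\beta$ vanishes at $\alpha=0$. Differentiate the first equation in $\alpha$ at that point. By (4.1) and Lemma 5(c),

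$$\dot\varepsilon=\varepsilon(\tilde Q+\beta_\alpha)|_{\alpha=0}=K+O(\varepsilon^{2/3}).\tag{6.2}$$

Applying $iP$ to the first equation in (6.1) and using (4.2), we get

$$\varphi_t=-\mathsf T_A\varphi-\mathcal F_2+iP(\beta f')+\text{const}.$$

We have $\gamma_t=\mathcal D\varphi_t-\dot\varepsilon\,\mathcal D\gamma$, and $\mathcal DP((w-c)X)=PX$ for every $X$. Together with (3.3), this gives the main equation:

$$\gamma_t=-\mathsf T_A\gamma-\dot\varepsilon\,\mathcal D\gamma+iP(\beta m)+\mathcal R,\qquad \mathcal R=if'(c)\,\mathcal DP\beta-\mathcal D\mathcal F_2.\tag{6.3}$$

By (3.2), $|\mathcal R|_{k+3/2}\lesssim Z_k$.

### 6.2. The bootstrap

**Proposition 7.** Given $E_0\ge1$ and $\lambda\in(0,1]$, there is $\varepsilon_*>0$ with the following property. Suppose that symmetric data, compatible to order $N$, satisfy $\varepsilon_0:=\varepsilon(0)<\varepsilon_*$ and, at $t=0$,

$$|\varphi(1)-1|+|\gamma-1|_n<\frac{\delta_0}2,\qquad \|v_j\|_{L^2}<E_0\varepsilon_0^{2-2j}\ \ (1\le j\le N),\qquad |\dot\varepsilon+\lambda|<\frac\lambda4.\tag{6.4}$$

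Then the maximal existence time satisfies $T\le2\varepsilon_0/\lambda$. On $[0,T)$ the surface is admissible, and (5.1) holds with some $E=E(E_0)$. As $t\to T$, we have $\varepsilon\to0$, the speed $\dot\varepsilon$ has a strictly negative limit, and $\gamma$ converges in $H^{11/4}$.

*Proof.* The constant $E>E_0$ is chosen in Step 1. We work on an interval $[0,t_1]$ on which (3.1) and (5.1) hold and

$$-2\lambda\le\dot\varepsilon\le-\lambda/2.\tag{6.5}$$

We shall improve all these bounds. Unless stated otherwise, constants may now depend on $E$ and $\lambda$. By (6.5),

$$\int_0^{t_1}\varepsilon^{-\theta}dt\lesssim\varepsilon_0^{1-\theta}\qquad(0\le\theta<1).$$

Put

$$h^2=\varepsilon^{-1/2}+\sum_{j=1}^N\varepsilon^{4j-4}\|\nabla v_j\|_{L^2}^2 .$$

**Step 1: energy estimates.** For $1\le j\le N$, test (2.2) with $v_j$. Integrate the pressure term by parts in time, in the manner of Hoff [13]. This gives

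$$\frac d{dt}\Big(\frac12\|v_j\|_{L^2}^2-\int p_{j-1}d_j\Big)+2\|\mathbb Dv_j\|_{L^2}^2=-\int G_j:\nabla v_j-\int p_{j-1}D_td_j.\tag{6.6}$$

For $j=N$, this identity is justified by taking a time difference quotient of the equation of order $N-1$ in Lagrangian coordinates. The difference quotient of $p_{N-1}$ is the time derivative of its Steklov average, so the same integration by parts applies. All resulting terms converge in the class of Section 2.

By (2.4) and (5.6),

$$\|d_j\|_{L^{3/2}}\lesssim\varepsilon^{2-2j},\qquad \|D_td_j\|_{L^{4/3}}\lesssim\varepsilon^{2-2j-1/8}h,\qquad \|D_td_j\|_{L^{3/2}}\lesssim\varepsilon^{2-2j-2/5}h .$$

By (5.7) there is a constant $C_1$, independent of $E$, such that

$$\mathcal E_j:=\frac12\|v_j\|_{L^2}^2-\int p_{j-1}d_j+C_1\|d_j\|_{L^{3/2}}^2\ \ge\ \frac14\|v_j\|_{L^2}^2-\delta_{j1}-\varepsilon^{6-4j}.\tag{6.7}$$

Using (5.5), (5.6) and the bounds on $d_j$ in (6.6), we get

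$$\dot{\mathcal E}_j+2\|\mathbb Dv_j\|_{L^2}^2\le C\varepsilon^{4-4j-2/5}h.$$

Let $\mathcal E=\sum_{j=1}^N\varepsilon^{4j-4}\mathcal E_j$. Since $\dot\varepsilon<0$, (6.7) shows that differentiating the weights contributes at most $C\varepsilon$. The inequalities of Korn and Young then give, for some $c_0>0$,

$$\dot{\mathcal E}+c_0h^2\le C\varepsilon^{-4/5}.$$

By (6.4) and (5.6), applied with $E_0$, we have $\mathcal E(0)\le C(E_0)$. Hence

$$\sum_{j=1}^N\varepsilon^{4j-4}\|v_j\|_{L^2}^2+\int_0^th^2\le C(E_0)+C(E,\lambda)\,\varepsilon_0^{1/5}.\tag{6.8}$$

Choose $E$ large in terms of $E_0$, and then $\varepsilon_*$ small. Then (5.1) holds with $E/2$ in place of $E$, and $\int_0^{t_1} h^2\lesssim1$.

**Step 2: the inertial terms.** For $1\le j<N$, test (2.2) with $v_{j+1}$:

$$\|v_{j+1}\|_{L^2}^2\lesssim\big(\|\nabla v_j\|_{L^2}+\|G_j\|_{L^2}\big)\|\nabla v_{j+1}\|_{L^2}+\|p_j\|_{L^3}\|d_{j+1}\|_{L^{3/2}}.$$

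Each term of $d_{j+1}$ contains a factor $\nabla v_i$ with $i\ge1$. Estimating that factor in $L^2$ and the other in $L^6$ gives $\|d_{j+1}\|_{L^{3/2}}\lesssim\varepsilon^{1-2j}h$. With (5.5) and (5.7), we obtain

$$\varepsilon\|v_{j+1}\|_{L^2}\lesssim\varepsilon^{2-2j}h.$$

Now use (5.5) and the version of (3.9) without pressure. Downward induction from $j=N$ gives

$$\|\nabla v_j\|_{2N-2j,2}\lesssim\varepsilon^{2-2j}h\qquad(1\le j\le N).\tag{6.9}$$

For $j=1$ this implies $\|F\|_{H^1}\lesssim h$ and $\|\tilde F\|_{H^{2N-1}(S_2)}\lesssim\varepsilon^{2-2N}h$. By (4.3) and interpolation,

$$|\mathcal R|_\sigma+|\beta|_\sigma\lesssim\varepsilon^{5/2-\sigma}h\qquad(5/2\le\sigma\le n).\tag{6.10}$$

**Step 3: the closing speed.** By (6.1), (4.3) and Lemma 5(a), $\|U_t\|_{L^2(\mathbb T)}\lesssim h$. For $t<t'\le t_1$, it follows that

$$\|U(t')-U(t)\|_{L^2}\lesssim(t'-t)^{1/2}\lesssim\varepsilon(t)^{1/2}.$$

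Combine (6.2), Lemma 5(b) and (4.5), with $\ell=\varepsilon(t)^{1/4}$:

$$|\dot\varepsilon(t')-\dot\varepsilon(t)|\lesssim\ell^{1/2}+\ell^{-3/2}\varepsilon(t)^{1/2}\lesssim\varepsilon(t)^{1/8}.\tag{6.11}$$

Taking $t=0$ improves (6.5).

**Step 4: the high norm of $\gamma$.** By Lemma 5(c), (6.2) and (3.4),

$$\|A\|_{L^\infty}\le(1+C\delta_0)\frac{|\dot\varepsilon|}{\varepsilon}+O(\varepsilon^{-1/3}),$$

where the constant multiplying $\delta_0$ is absolute. Lemma 3 and (3.2) therefore give

$$|\mathsf T_A\gamma+\dot\varepsilon\,\mathcal D\gamma|_n\le\Big((2+C\delta_0)\frac{|\dot\varepsilon|}\varepsilon+O(\varepsilon^{-1/3})\Big)|\gamma|_n.$$

Next consider $iP(\beta m)$. Let $J=(1+|\Lambda|)^n$. The standard commutator estimate gives

$$\|[J,\beta]m\|_{L^2}\lesssim|\beta|_{5/3}|m|_{n-1}+|\beta|_n|m|_1\lesssim\varepsilon^{-1/3}|\gamma|_n+\varepsilon^{5/2-n}h.$$

It remains to bound $\operatorname{Re}\langle i\beta Jm,J\gamma\rangle$, where $im=\gamma_\alpha-i\gamma-ic\,\mathcal D\gamma$. The first two terms contribute $O(\varepsilon^{-1/3}|\gamma|_n^2)$, after an integration by parts in the first.

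The third term obeys the same bound. Indeed, $\beta$ vanishes at $w=1$, so $|\beta|\lesssim\varepsilon^{-1/3}|w-c|$ pointwise on $\mathbb T$, while

$$\|(w-c)J\mathcal D\gamma\|_{L^2}\lesssim|\gamma-\gamma(c)|_n+|\mathcal D\gamma|_{n-1}\lesssim|\gamma|_n.$$

The $H^n$ energy estimate for (6.3) is justified by mollification, as for any transport equation. For small $\delta_0$ and $\varepsilon_*$, it reads

$$\frac d{dt}|\gamma|_n\le\frac52\,\frac{|\dot\varepsilon|}{\varepsilon}\,|\gamma|_n+C\varepsilon^{5/2-n}h .$$

Thus $\frac d{dt}(\varepsilon^{5/2}|\gamma|_n)\le C\varepsilon^{5-n}h$. Since $n\ge\frac{13}2$, we have $\int_0^t\varepsilon^{10-2n}\lesssim\varepsilon(t)^{11-2n}$. The Cauchy–Schwarz inequality now gives

$$|\gamma|_n\lesssim\varepsilon^{3-n}.\tag{6.12}$$

This improves the last bound in (3.1) by a factor $C\varepsilon^{1/2}$.

**Step 5: the low norm of $\gamma$.** Apply the second bound of Lemma 3 to (6.3), using Lemma 5(a). Together with (6.10), $\|\beta\|_{L^\infty}\lesssim1$ and the product inequality, this gives

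$$|\gamma_t|_{11/4}\lesssim|\gamma|_{15/4+\kappa}+\varepsilon^{-1/4}h .$$

Interpolating between $|\gamma|_{11/4}\lesssim1$ and (6.12), we find

$$|\gamma|_{15/4+\kappa}\lesssim\varepsilon^{-\theta},\qquad \theta=(1+\kappa)\,\frac{n-3}{n-11/4}.$$

For small $\kappa$ we have $\theta<1$. Therefore

$$\int_0^{t_1}|\gamma_t|_{11/4}\,dt\lesssim\varepsilon_0^{1-\theta}+\varepsilon_0^{1/4}.\tag{6.13}$$

Also, $|\partial_t\varphi(1)|\le\|U\|_{L^\infty}\lesssim1$ by (6.1). So the middle bound in (3.1) is improved as well.

**Step 6: conclusion.** By continuity, all these estimates hold on $[0,T)$. Then (6.5) forces $T\le2\varepsilon_0/\lambda$.

Suppose that $\varepsilon$ had a positive limit at $T$. By (3.5) and (6.12), $\eta$ would stay bounded in $H^n$. By (5.3), (6.9) and (3.9), all the norms of $v_j$ and $p_j$ in the local existence theorem would be finite up to $T$. The weak limits at time $T$ would be compatible data, so the solution would continue past $T$. This is a contradiction, and hence $\varepsilon\to0$.

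The convergence of $\dot\varepsilon$ and of $\gamma$ follows from (6.11) and (6.13). ∎

## 7. Construction of the data

In this section $\Omega$ is the domain under the trochoid (1.2), and $\varepsilon=\varepsilon_0$. Thus $f=\zeta-icw$ and $f'=1-cw$.

### 7.1. A Stokes flow that closes the trough

Put $\tilde Q=-w/f'$, and define

$$2\tilde v=-iw-\frac i{\bar w}-i\Big(2\operatorname{Im}f+c\bar w+\frac c{\bar w}\Big)\overline{\tilde Q},\qquad \tilde p=-2\operatorname{Re}\tilde Q .$$

Then $\partial_zv=i\operatorname{Im}Q$. So $v$ is divergence free, and $\partial_zv-p/2=Q$ is holomorphic. On $\mathbb T$ the bracket vanishes, so $U=-iw$ and $U_\alpha=-w=f'\tilde Q$. By (4.1), $(v,p)$ solves the homogeneous Stokes equations with zero traction on the surface.

Subtract a constant vertical velocity so that $v$ has a periodic stream function. Multiply the stream function and the pressure by a cutoff in $y$ equal to $1$ for $y\ge-2$ and to $0$ for $y\le-3$.

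We obtain a symmetric solution $(u^*,p^*)$ of $\mathrm{St}(F^*,0,0)$. The force $F^*$ is supported in $-3\le y\le-2$ and is bounded uniformly in $\varepsilon$. The trace $U^*$ satisfies

$$\mathcal K_\ell(U^*)=-1+O(\ell).\tag{7.1}$$

### 7.2. The compatibility conditions

**Lemma 8.** There is $E_0$ with the following property. For all sufficiently small $\lambda$ and $\varepsilon$, there is a symmetric $u_{\rm in}\in C^\infty(\overline\Omega)$, compatible to order $N$, such that $\|v_j\|_{L^2}<E_0\varepsilon^{2-2j}$ for $1\le j\le N$, and

$$\|u_{\rm in}-\lambda u^*\|_{H^1}\lesssim\varepsilon,\qquad \|u_{\rm in}\|_{W^{1,3}}\lesssim\lambda+\varepsilon^{1/4}.$$

*Proof.* We solve (2.2) for $0\le j\le N$ by Schauder's theorem. The trochoid is admissible for every $N$, so Lemma 6 may be used with $N+1$ in place of $N$. Take $M=2N+1$.

Let $\mathcal X$ be the set of families $(G_j,d_j)_{j=1}^N$, with the parity of a symmetric solution, that satisfy (5.2) and

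$$\|(G_j,d_j)\|_{L^{3/2}}\le\varepsilon^{2-2j}.\tag{7.2}$$

This is a closed, bounded, convex subset of $\prod_jH^{M-2j}(\Omega)$. Fix an element of $\mathcal X$.

**The linear hierarchy.** Let $-\mathcal LF$ be the velocity that solves $\mathrm{St}(F,0,0)$. The operator $\mathcal L$ is compact, self-adjoint and nonnegative on $L^2$, and

$$\|\mathcal LF\|_{H^1}^2\lesssim\langle \mathcal LF,F\rangle.\tag{7.3}$$

Let $\xi_j$ be the velocity that solves $\mathrm{St}(0,G_j,d_j)$. If $(v,p)$ solves $\mathrm{St}(F,0,0)$, testing each problem with the velocity of the other gives

$$\int F\cdot\xi_j=\int p\,d_j+G_j:\nabla v .$$

By Lemma 5(a) with $q=3$ and by (7.2), $\|\xi_j\|_{L^2}\lesssim\varepsilon^{2-2j}$.

The hierarchy (2.2) now reads

$$v_0=-\mathcal L(v_1+ge_2),\qquad v_j=\xi_j-\mathcal Lv_{j+1}\quad(1\le j\le N).\tag{7.4}$$

Let $\Pi$ be the spectral projection of $\mathcal L$ onto the eigenvalues larger than $\varepsilon^2$, and let $\Pi'=I-\Pi$. We impose

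$$\Pi(v_1+ge_2)=\lambda\Pi F^*,\qquad \Pi'v_{N+1}=0 .$$

Solve (7.4) for $\Pi v_j$ by increasing $j$, using $\|\mathcal L^{-1}\Pi\|\le\varepsilon^{-2}$. Solve it for $\Pi'v_j$ by decreasing $j$, using $\|\mathcal L\Pi'\|\le\varepsilon^2$. This gives a unique solution, with

$$\|v_j\|_{L^2}<E_0\,\varepsilon^{2-2j}\qquad(1\le j\le N+1),$$

where $E_0$ is independent of $\varepsilon$ and of $\lambda\le1$. Thus Lemma 6 applies.

**Smallness of the velocity gradients.** We have $v_0-\lambda u^*=-\mathcal L\Pi'(v_1+ge_2-\lambda F^*)$. So (7.3) gives $\|v_0-\lambda u^*\|_{H^1}\lesssim\varepsilon$.

For $1\le j\le N$, (7.3), (7.4) and (3.7) give

$$\|\nabla v_j\|_{L^2}\lesssim\|\nabla\xi_j\|_{L^2}+\langle\xi_j-v_j,v_{j+1}\rangle^{1/2}\lesssim\varepsilon^{1-2j}.$$

Interpolate with the $L^q$ bounds from (5.3) and Lemma 5(a), for $q$ close to $4$. This yields

$$\|\nabla v_j\|_{L^3}\lesssim(\lambda+\varepsilon^{1/4})\,\varepsilon^{-2j}\qquad(0\le j\le N).\tag{7.5}$$

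**The fixed point.** Define a new family $(\hat G_j,\hat d_j)$ by evaluating the polynomials of Section 2 on the $Y_i$ just constructed. By (5.4), for small $\varepsilon$ this family satisfies (5.2), even with one more derivative.

Each quadratic monomial contains a velocity gradient. By (7.5) and (5.3), its $L^{3/2}$ norm is $\lesssim(\lambda+\varepsilon^{1/4})\varepsilon^{2-2j}$. By (5.4), the monomials of higher degree have $L^2$ norm $\lesssim\varepsilon^{3-2j-\kappa}$. So (7.2) holds for small $\lambda$ and $\varepsilon$.

We have thus defined a continuous map $\mathcal X\to\mathcal X$. Its image is precompact because of the extra derivative. By Schauder's theorem it has a fixed point, and then $u_{\rm in}=v_0$ is compatible to order $N$.

**Smoothness.** The function $v_{N+1}=\Pi v_{N+1}$ is a finite sum of Stokes eigenfunctions on a smooth domain, so it is smooth. Suppose that $Y_j\in H^{M'-2j}$ for all $j\le N$, with $M'\ge M$. Then $(G_j,d_j)\in H^{M'+1-2j}$. Elliptic regularity and downward induction on $j$ give $Y_j\in H^{M'+1-2j}$. Hence $u_{\rm in}\in C^\infty(\overline\Omega)$. ∎

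## 8. Proof of the main results

*Proof of Theorem 1.* Take the data of Lemma 8, fixing $\lambda$ small first and then taking $\varepsilon_0$ small. By conformal invariance of the Dirichlet integral,

$$\|U-\lambda U^*\|_{L^2(\mathbb T)}\lesssim\varepsilon_0\qquad\text{at }t=0.$$

Use (6.2), Lemma 5(b), (4.5) and (7.1) with $\ell=\varepsilon_0^{1/2}$. They give

$$\dot\varepsilon(0)=-\lambda+O(\varepsilon_0^{1/4}).$$

So (6.4) holds, and Proposition 7 applies with $T<\delta$. The hypotheses of that proposition are strict inequalities between quantities that depend continuously on the data in $C^\infty$. They therefore hold for all nearby symmetric compatible data. It remains to deduce statements 1–3 from the conclusions of the proposition.

We have $\varepsilon=(\lambda_T+o(1))(T-t)$, where $\lambda_T=-\lim\dot\varepsilon>0$. Since $\gamma$ converges in $H^{11/4}$ and $c\to1$, (3.2) shows that $m$ converges in $H^{7/4}\subset C^1$ to a limit $m_T$. Its Taylor coefficients are real, so on $\mathbb T$

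$$m_T=-\mu+i\mu_1\alpha+o(\alpha),$$

with real numbers $\mu=1+O(\delta_0)$ and $\mu_1=O(\delta_0)$.

**Statement 1.** The bounds on $u$ follow from Lemma 5(a), (5.1) and the uniform Sobolev inequality. By (3.5), for $0\le\alpha<\alpha'\le\pi$, the increment of $x$ is $\gtrsim\alpha'^3-\alpha^3$ and that of $y$ is $\lesssim\alpha'^2-\alpha^2$. This gives the $C^{2/3}$ bound.

By (3.3), $f|_{\mathbb T}$ converges in $C^2$, and its limit satisfies $\operatorname{Re}f'\simeq\alpha^2$. So the limit curve is a graph, and it is $C^2$ away from $x=0$.

**Statement 2.** By (3.3), as $(\alpha,t)\to(0,T)$,

$$x_\alpha=(1+o(1))\big(\varepsilon+(\tfrac\mu2+\mu_1)\alpha^2\big),\qquad y_\alpha=(\mu+o(1))\,\alpha .$$

Integrating in $\alpha$ gives

$$x=(1+o(1))\big(\varepsilon\alpha+\tfrac16(\mu+2\mu_1)\alpha^3\big),\qquad \Delta\eta=(1+o(1))\,\tfrac\mu2\alpha^2 .$$

Eliminating $\alpha$ gives the stated profile, with $a_1=\lambda_T(2/\mu)^{1/2}$ and $a_2=\frac16(\mu+2\mu_1)(2/\mu)^{3/2}$.

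**Statement 3.** By Lemma 5(c), (6.2) and (3.3), uniformly on $S_{1/2}$,

$$(T-t)\,\tilde Q=-\frac{\varepsilon}{\varepsilon+\mu(1-w)}+o(1).$$

In the rest of the fluid, $(T-t)Q=o(1)$.

The denominator has real part at least $\varepsilon$. So the real part of the fraction is at most $1$, and its imaginary part is at most $\frac12$ in absolute value. The first bound is attained at $w=1$. The second is attained asymptotically on $\mathbb T$ at $\alpha=\pm\varepsilon/\mu$. Since $2Q=i\operatorname{curl}u-p$, both limits follow. ∎

*Proof of Corollary 2.* Let $r=L/(2\pi k)$, with $k$ a large integer. Measure length in units of $r$, time in units of $r^2/\nu$, and velocity in units of $\nu/r$. Solutions of period $L/k$ then correspond to solutions with viscosity $1$, period $2\pi$, depth $b/r\ge4$ and gravity $gr^3/\nu^2$.

The trochoids (1.2) are bounded in $C^{2/3}$ by an absolute constant. So in the original variables $\|\eta_{\rm in}\|_{C^{2/3}}\le Cr^{1/3}$, which is at most $\delta/2$ for large $k$. Fix such a $k$, and apply Theorem 1 with a sufficiently small value of its parameter $\delta$.

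Extending the solution independently of a second horizontal variable gives the three-dimensional statement. ∎
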